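# Bi-Lipschitz equivalent hypersurface cones with different degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 12$ we construct two normal hypersurface cones in $\mathbb C^n$ that are semialgebraically bi-Lipschitz equivalent and have different degrees. We also show that two explicit isolated complete intersection singularities in $\mathbb C^5$, of multiplicities 4 and 6, are ambient bi-Lipschitz equivalent. The ambient dimension 5 is the smallest possible.

## 1. Introduction

Subsets of $\mathbb C^n$ carry the Euclidean (outer) distance. A bi-Lipschitz equivalence is *ambient* if it is induced by a bi-Lipschitz homeomorphism of $\mathbb C^n$. All equivalences of cones preserve the origin. The multiplicity of a cone at the origin is its degree.

**Known results.** Multiplicity is a bi-Lipschitz invariant of complex analytic germs of dimension at most 2 (Fernández de Bobadilla, Fernandes and Sampaio [BFS]). Birbrair, Fernandes, Sampaio and Verbitsky [BFSV] showed that this fails in dimension at least 3.

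For each $k\ge3$, Fernandes, Jelonek and Sampaio [FJS1] found infinitely many $k$-dimensional cones with isolated singularities and different degrees that are semialgebraically bi-Lipschitz equivalent. Their cones lie in $\mathbb C^{2k}$, and their method gives ambient equivalence in $\mathbb C^{2k+2}$.

For pairs of hypersurfaces, the Lipschitz results I know of are all positive.

- Bi-Lipschitz equivalent Brieskorn–Pham hypersurfaces have the same multiplicity. Homeomorphic hypersurface cones with isolated singularities have the same degree [FJS2].
- Sampaio [Sa] proved that the multiplicity of a hypersurface is an ambient bi-Lipschitz invariant when the components of its tangent cone have singular loci of dimension at most 2. This covers all hypersurfaces in $\mathbb C^n$ with $n\le4$.

The recently announced counterexamples to Zariski's topological multiplicity conjecture provide only homeomorphisms; see the account in [Sa].

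**New results.** Our first theorem gives examples in codimension one, for the same equivalence relation as in the main theorem of [FJS1].

**Theorem A.** *For every $n\ge12$ there are irreducible homogeneous polynomials $f,f'$ on $\mathbb C^n$ with $\deg f\ne\deg f'$ whose zero sets are normal and semialgebraically bi-Lipschitz equivalent. Infinitely many pairs of degrees occur.*

These cones have non-isolated singularities, as they must by [FJS2]. Our second theorem gives ambient equivalence in codimension two, with isolated singularities.

**Theorem B.** *There is a semialgebraic bi-Lipschitz homeomorphism of $(\mathbb C^5,0)$ that carries*
$$V_4=\{x_5=x_1^4+x_2^4+x_3^4+x_4^4=0\}\quad\text{onto}\quad V_6=\Big\{\sum_{i=1}^5x_i^2=\sum_{i=1}^5x_i^3=0\Big\}.$$
*These cones have isolated singularities and multiplicities 4 and 6.*

**Corollary C.** *Multiplicity is an ambient bi-Lipschitz invariant of pure-dimensional analytic germs in $\mathbb C^n$ if and only if $n\le4$. It fails to be one for germs of each dimension $k$ with $3\le k\le n-2$.*

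The positive part of the corollary is [BFS] and [Sa]. For the negative part, take $V_i\times\mathbb C^{k-3}\times\{0\}$.

The ambient question for hypersurfaces in $\mathbb C^n$, $n\ge5$, is not settled here. We do not claim that the maps of Theorem A extend to homeomorphisms of $\mathbb C^n$.

**Method.** Theorem A uses polynomials $\operatorname{Pf}(A)+u^3+v^5+w^{15241}$. The corresponding projective hypersurface $X$ is singular along a smooth surface $Z$, and the transversal singularity has the standard sphere as its link. We prove that $\chi(X)$ and $\chi(Z)$ determine the bi-Lipschitz type of the cone. We then solve the resulting Diophantine equations with different degrees.

The reduction to links, and the use of Smale's classification of 5-manifolds, come from [BFSV]. The Parusiński–Pragacz formula is also used in [Sa], where singular loci of projective dimension two are noted as the obstacle to that method. Matching invariants by power sums is in the spirit of Libgober and Wood [LW]. The differential topology follows ideas of Haefliger–Hirsch [HH], Levine [Le1] and Wall [Wa1, Wa2].

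## 2. Two tools

*Nash* means smooth and semialgebraic. Every smooth map between compact Nash manifolds can be $C^1$-approximated by Nash maps: approximate by a polynomial map and apply the nearest-point retraction.

We write $\pi:S^{2n-1}\to\mathbb P^{n-1}$ for the Hopf map and its restrictions, and $h$ for the hyperplane class. Homology has integer coefficients.

### 2.1. From links to cones

**Lemma 1.** *Let $L,L'$ be compact semialgebraic subsets of unit spheres. Let $Y\subset L$ and $Y'\subset L'$ be closed subsets whose complements are Nash submanifolds. Suppose that a homeomorphism $\phi:(L,Y)\to(L',Y')$ is a diffeomorphism off $Y$, and is semialgebraic and bi-Lipschitz near $Y$.*

*Then there is a semialgebraic bi-Lipschitz homeomorphism $L\to L'$ equal to $\phi$ near $Y$. Its radial extension is a semialgebraic bi-Lipschitz homeomorphism of the cones.*

*Proof.* Let $U$ be an open neighbourhood of $Y$ on which $\phi$ is semialgebraic. Choose a semialgebraic $C^1$ function $\eta:L\to[0,1]$ that is $0$ near $Y$ and $1$ outside a compact subset of $U$. Let $\Pi$ be a polynomial map that is $C^1$-close to $\phi$ on $\operatorname{supp}\eta$. Let $r$ be the nearest-point retraction onto $L'\setminus Y'$.

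Define $\phi_1=r((1-\eta)\phi+\eta\Pi)$ on $\operatorname{supp}\eta$, and $\phi_1=\phi$ elsewhere. This map is semialgebraic. On $L\setminus Y$ it is a compactly supported $C^1$-small perturbation of $\phi$, hence a $C^1$ diffeomorphism onto $L'\setminus Y'$. So $\phi_1$ is a locally bi-Lipschitz homeomorphism of compact sets, and is therefore bi-Lipschitz.

The last assertion follows from the identity $|sx-ty|^2=(s-t)^2+st|x-y|^2$ for unit vectors $x,y$. ∎

### 2.2. A parity invariant of 3-spheres

We use the following standard facts.

- $\pi_3(SO)=\mathbb Z$, and $\pi_i(SO)=0$ for $i=2,4,5$.
- $\pi_3SO(6)\to\pi_3SO$ is an isomorphism, and $\pi_3SO(3)\to\pi_3SO$ has image $2\mathbb Z$.
- The stable bundle over $S^4$ with clutching class $o\in\pi_3SO$ has $p_1=\pm2o$.

Let $M$ be a 6-manifold with a stable framing $\tau$, and let $S\subset M$ be an embedded 3-sphere. Its normal bundle is trivial, since $\pi_2SO(3)=0$. A normal framing and the standard isomorphism $TS^3\oplus\mathbb R=\mathbb R^4$ give a second stable framing of $TM|_S$. It differs from $\tau$ by a class $o\in\pi_3(SO)$. Put
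$$q_\tau(S)=o\bmod 2.$$
This does not depend on the normal framing, and it has three properties.

**(q1)** Changing $\tau$ by a map $\alpha:M\to SO$ changes $q_\tau(S)$ by the class of $\alpha|_S$ modulo 2.

**(q2)** If $M$ is open in $\mathbb R^6$ and $\tau$ is standard, then $q_\tau(S)=0$. Indeed, the framed sphere defines an element of $\pi_6(S^3)=\mathbb Z/12$. Its stabilization is $\pm J(o)\in\pi_3^s=\mathbb Z/24$, and $J$ is onto. So $o$ is even.

**(q3)** If $M$ is 2-connected, then $q_\tau$ is the Kervaire form. It depends only on $[S]\in H_3(M)$, and $q_\tau(x+y)=q_\tau(x)+q_\tau(y)+x\cdot y$ modulo 2; see [Le2].

Now let $Z\subset\mathbb P^{n-1}$ be a smooth projective surface whose link $P=\pi^{-1}(Z)$ is simply connected. By the homotopy sequence, $Z$ is simply connected and $h:H_2(Z)\to\mathbb Z$ is onto, with kernel $H_2(P)$. Thus
$$H_2(P)\cong\mathbb Z^{\chi(Z)-3}.\tag{1}$$

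Represent a class $\gamma\in H_2(Z)$ with $h(\gamma)=1$ by a generic smooth immersion $j:\mathbb P^1\to Z$. It lifts to an $S^1$-equivariant immersion $S^3\to P$. A real function on $\mathbb P^1$ that separates the two preimages of each double point turns this lift into an embedded sphere $S_j\subset P\times\mathbb R$.

The classes $\gamma$ with $h(\gamma)=1$ generate $H_2(Z)$. The Gysin map $H_2(Z)\to H_3(P)$ is onto because $H_3(Z)=0$. Hence *the spheres $S_j$ generate $H_3(P)$.*

**Lemma 2.** *Suppose that the normal bundle of $Z$ satisfies $j^*N_Z\cong\bigoplus_i\mathcal O(e_i)$ as a smooth complex bundle. Trivialize the pull-back of each summand to $S^3$. This frames the normal bundle of $P\subset S^{2n-1}$ along $S_j$, and so gives a stable tangent framing $\tau$ along $S_j$. Then*
$$q_\tau(S_j)\equiv\tfrac12\Big(2+\epsilon+\sum e_i^2-n\Big)\pmod2,$$
*where $\epsilon\in\{0,1\}$ is congruent to $n+\sum e_i$ modulo 2.*

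*Proof.* Let $\nu\cong\mathcal O(k)$ be the normal plane bundle of $j$. The class $o$ is represented by the $S^1$-equivariant isomorphism of trivialized real bundles
$$(TS^3\oplus\mathbb R)\oplus\pi^*\nu\oplus\pi^*j^*N_Z\cong S^3\times\mathbb C^n.$$
This descends to a real isomorphism over $\mathbb P^1$,
$$\mathcal O(1)^2\oplus\mathcal O(k)\oplus\bigoplus\mathcal O(e_i)\cong\mathcal O(1)^n.$$
Comparing $w_2$ gives $k\equiv\epsilon\pmod 2$, so $k^2\equiv\epsilon\pmod4$.

Both sides extend over $\mathbb P^2=\mathbb P^1\cup_\pi D^4$. Their stable difference is pulled back from the bundle on $\mathbb P^2/\mathbb P^1=S^4$ with clutching class $\pm o$. Comparing $p_1$ gives $\pm2o=2+k^2+\sum e_i^2-n$. ∎

## 3. Proof of Theorem B

Write either cone as $\{f_1=f_2=0\}$, with degrees $(e_1,e_2)=(1,4)$ or $(2,3)$. By the Jacobian criterion its base is a smooth complete intersection. It is a K3 surface, so its Euler characteristic is 24.

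Let $P\subset S^9$ be the link, and put
$$F=\{x\in S^9:f_1(x)=0,\ f_2(x)\in\mathbb R_{\ge0}\}.$$
This is a compact 6-manifold with boundary $P$, normally framed by $(f_1,\operatorname{Im}f_2)$. Radial scaling identifies its interior with the Milnor fibre $\{f_1=0,f_2=1\}$. By Hamm [Ham], $P$ is simply connected and $F$ has the homotopy type of a wedge of 3-spheres. By Smale [Sm2], $F$ is a 6-disc with 3-handles attached.

**The forms.** By (1), $H_2(P)=\mathbb Z^{21}$. The exact sequence
$$0\to H_3(P)\to H_3(F)\to H_3(F)^*\to H_2(P)\to0$$
shows that the intersection form is the sum of its radical $H_3(P)\cong\mathbb Z^{21}$ and a unimodular skew form.

Lemma 2 computes $q$ on a sphere $S_j$ in a collar of $P$. In the two cases it gives
$$\tfrac12(2+1+16-5)=7,\qquad \tfrac12(2+4+9-5)=5.$$
So in both cases $q$ is a nonzero homomorphism on the radical.

Choose a basis $r_1,\dots,r_{21}$ of the radical with $q(r_1)=1$ and $q(r_i)=0$ for $i>1$. Choose a symplectic basis of a complement. By adding $r_1$ to its members where necessary, make $q$ vanish on all of them. Thus the rank of $H_3(F)$ determines the intersection form together with $q$.

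We can raise this rank by 2 without moving $\partial F$: take an interior framed connected sum, inside $S^9$, with a small standard $S^3\times S^3$. So the two links bound normally framed handlebodies whose forms are isomorphic, by an isomorphism preserving $q$.

By Wall [Wa1], every isometry between the intersection forms of such 6-dimensional handlebodies is induced by a diffeomorphism. We therefore have two normally framed embeddings of one handlebody $F$ in $S^9$, inducing the same $q$.

**The isotopy.** Make the embeddings agree near the 0-handle, and thicken that handle to a 9-ball. The cores of the 3-handles are discs in the complementary 9-ball. Since $9\ge2\cdot3+2$, general position makes the embeddings agree on the cores as well.

A thickening of a core is determined up to isotopy by a field of 3-frames in its rank 6 normal bundle. The two thickenings therefore differ by an element of
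$$\pi_3\big(SO(6)/SO(3)\big)=\pi_3(SO)/2.$$
To compute it, complete the core to a sphere $S\subset F$ using a disc in the 0-handle, and frame the normal bundle of $S$ in $F$. Adding the normal framing of either embedding of $F$ gives a normal framing of $S$ in $S^9$. The element in question is the difference of these two framings modulo 2. By definition this is the difference of the two values of $q(S)$, which is zero.

Hence the embeddings are isotopic, and some diffeomorphism $\phi$ of $S^9$ carries one link $P$ to the other.

Approximate $\phi|_P$, and the induced isomorphism of normal bundles, by Nash maps. By isotopy extension and uniqueness of tubular neighbourhoods, we may then assume that $\phi$ is Nash near $P$. Lemma 1, with $L=L'=S^9$ and $Y=P$, finishes the proof. ∎

## 4. The hypersurfaces

### 4.1. The transversal singularity

Put $c=15\cdot1016+1=15241$ and $D=15c$. Define
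$$g=y_1y_2+y_3y_4+y_5y_6+u^3+v^5+w^c,\qquad C=g^{-1}(0)\subset\mathbb C^9.$$
The Milnor number of $g$ is $\mu=8(c-1)$.

**Lemma 3.** *There is a homeomorphism $(C,0)\to(\mathbb R^{16},0)$ that is a diffeomorphism off the origin.*

*Proof.* Since $g$ is weighted homogeneous, it suffices to show that its link is the standard $S^{15}$. The link is the Brieskorn manifold with exponents $(2,2,2,2,2,2,3,5,c)$. Each of $3,5,c$ is coprime to all the other exponents, so the link is a homotopy sphere [Br]. Its class in $bP_{16}\cong\mathbb Z/8128$ is one eighth of the signature of the Milnor fibre [KM].

By Brieskorn's formula [Br], this signature is, up to sign,
$$\sum_{i=1}^2\sum_{j=1}^4\sum_{l=1}^{c-1}(-1)^{\lfloor i/3+j/5+l/c\rfloor}.$$
Put $k=1016$ and $s=5i+3j$. The inner sum is $(15-2s)k$ for $s=8,11,13,14$, and $(2s-45)k$ for $s=16,17,19,22$. The total is $-64k=-8\cdot8128$. ∎

### 4.2. The construction

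Call a list $a=(a_1,\dots,a_{2m})$ of positive integers *admissible* if $m\ge4$ and $d=\sum a_i$ is an odd multiple of $D$. Put $(d_1,d_2,d_3)=(d/3,d/5,d/c)$.

On $\mathbb C^{12}$, choose a general skew-symmetric matrix $A$ of forms with $\deg A_{ij}=a_i+a_j$. Choose general forms $u,v,w$ of degrees $d_1,d_2,d_3$. Then
$$f=\operatorname{Pf}(A)+u^3+v^5+w^c$$
is homogeneous of degree $d$. Let $V\subset\mathbb C^{12}$, $X\subset\mathbb P^{11}$ and $L\subset S^{23}$ be its zero sets.

Consider the map
$$\Psi=(A,u,v,w):\mathbb C^{12}\to W=\Lambda^2\mathbb C^{2m}\oplus\mathbb C^3.$$
The hypersurface $\{\operatorname{Pf}+u^3+v^5+w^c=0\}\subset W$ is singular exactly where $u=v=w=0$ and the corank is at least 4. The corank 4 part $\Sigma$ of this locus is smooth of codimension 9 in $W$. The parts of higher corank have codimension at least 18.

At each $x\ne0$, evaluation maps the space of all $\Psi$ onto $W$. So, off the origin, a general $\Psi$ is transverse to all these strata and to the smooth part of the hypersurface. In particular it misses the strata of codimension at least 18.

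It follows that $\operatorname{Sing}X$ is the smooth surface $Z=\Psi^{-1}(\Sigma)/\mathbb C^*$, which is nonempty by Lemma 4 below. The singular locus has codimension 8 in $V$. Hence $f$ is irreducible, and $V$ is normal of degree $d$. Let $P=\pi^{-1}(Z)\subset L$.

**Local form.** Let $x_0\in\Psi^{-1}(\Sigma)$. Choose $G\in GL_{2m}(\mathbb C)$ whose first four columns span $\ker A(x_0)$, and write
$$G^TAG=\begin{pmatrix}A_1&B\\-B^T&A_2\end{pmatrix}$$
with $A_1$ of size 4. Near $x_0$ the block $A_2$ is invertible, and
$$\operatorname{Pf}A=(\det G)^{-1}\operatorname{Pf}(A_2)\operatorname{Pf}(A_1+BA_2^{-1}B^T)=y_1y_2+y_3y_4+y_5y_6.\tag{2}$$
Here the $y_i$ are the six entries of the Schur complement, with signs and the unit factor absorbed into $y_1,y_3,y_5$.

By transversality, $(y,u,v,w)$ is a submersion at $x_0$. So along $Z$ the hypersurface $X$ is locally $\mathbb C^2\times C$. By Lemma 3, $X$ is a closed topological 20-manifold.

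**Lemma 4.** *$P$ is nonempty, connected and simply connected.*

*Proof.* We use the Lefschetz theorem of Goresky and MacPherson ([GM, Part II, §§1.1–1.2]; see also [FL, §9]). Let $\mathcal X\subset\mathbb P^N$ be smooth, connected and locally closed. Let $H_\varepsilon$ be a small $\varepsilon$-neighbourhood of any linear subspace $H$. Then the pair $(\mathcal X,\mathcal X\cap H_\varepsilon)$ is $(\dim\mathcal X-\operatorname{codim}H)$-connected.

First, $\Sigma$ is simply connected. It is a $GL_{2m}$-orbit whose stabilizer is connected with Levi factor $GL_4\times Sp_{2m-4}$, and $\pi_1GL_4\to\pi_1GL_{2m}$ is onto.

Let $\Psi_1,\dots,\Psi_k$ be the components of $\Psi$, of degrees $e_j\ge2$. Introduce variables $s_1,\dots,s_k,z$ and put
$$\widetilde\Psi_j(x,s,z)=\Psi_j(x)+s_jz^{e_j-1}.$$
This map is a submersion where $z\ne0$. Where $z=0$ it is transverse to $\Sigma$, because $\Psi$ is. So $\widehat{\mathcal X}=\widetilde\Psi^{-1}(\Sigma)$ is a smooth punctured cone of pure dimension $k+4$.

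Its part $z=0$ has dimension at most $k+3$, and its part $z\ne0$ is isomorphic to $\mathbb C^{12}\times\Sigma\times\mathbb C^*$. Hence it is connected.

Let $\mathcal X=\widehat{\mathcal X}/\mathbb C^*$ and $H=\{s=z=0\}$. Then $\dim\mathcal X-\operatorname{codim}H=2$. The closure of $\mathcal X$ meets $H$ only in $Z\subset\mathcal X$, and the intersection is transverse. So $\mathcal X\cap H_\varepsilon$ is a tubular neighbourhood of $Z$.

Thus $(\mathcal X,Z)$ is 2-connected, and so is $(\widehat{\mathcal X},\Psi^{-1}\Sigma)$. In particular, $\Psi^{-1}\Sigma\simeq P$ is nonempty and connected, and its fundamental group injects into $\pi_1\widehat{\mathcal X}$.

The homotopy $x\mapsto(x,0,t)$, $0\le t\le1$, moves $\Psi^{-1}\Sigma$ inside $\widehat{\mathcal X}$ into the slice $\{z=1\}\cong\mathbb C^{12}\times\Sigma$. This slice is simply connected, so $\pi_1P=1$. ∎

### 4.3. Euler characteristics

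Let $E=\bigoplus\mathcal O(a_i)$. On $Z$, the map $A:E^*\to E$ has a rank 4 cokernel $\mathcal F$ and kernel $\mathcal F^*$. Hence $2c_1(\mathcal F)=2c_1(E)$. Since $H^2(Z)$ is torsion-free, we have
$$c_1(\mathcal F)=dh,\qquad N_Z=\Lambda^2\mathcal F\oplus\mathcal O(d_1)\oplus\mathcal O(d_2)\oplus\mathcal O(d_3).\tag{3}$$

Pragacz's formula for skew-symmetric degeneracy loci [Pr] gives, for partitions $\lambda$ with $|\lambda|\le2$,
$$\int_Zs_\lambda(\mathcal F)\,h^{2-|\lambda|}=d_1d_2d_3\,\mathsf P_{\lambda+(3,2,1)}(a).\tag{4}$$
Here $s_\lambda$ is the Schur polynomial, so $s_{(1,1)}=c_2$, and $\mathsf P$ is Schur's $P$-polynomial.

To see (4), pass to the Grassmann bundle of rank 4 quotients of $E$, with tautological kernel $\mathcal R$. There $Z$ is the zero scheme of a section of $(\Lambda^2E/\Lambda^2\mathcal R)\oplus\bigoplus\mathcal O(d_i)$. Pushing forward gives $d_1d_2d_3$ times
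$$\sum_{\sigma\in S_{2m}/S_{2m-4}}\sigma\Big(a^{\lambda+(3,2,1,0)}\prod_{i\le4,\ i<j}\frac{a_i+a_j}{a_i-a_j}\Big).$$
The sum over the fourth index contributes 1, because $2m-3$ is odd. What remains is the defining formula for $\mathsf P$ [Mac, III.2 and III.8].

Put $p_k=\sum a_i^k$, $\mathsf S=\mathsf P_{(3,2,1)}$ and $\mathsf R=\mathsf P_{(4,3,1)}$. Then
$$45\,\mathsf S=p_1^6-5p_1^3p_3-5p_3^2+9p_1p_5,\qquad \mathsf R=-\tfrac17p_1p_7+\mathsf R_0(p_1,p_3,p_5),\tag{5}$$
where $\mathsf R_0$ is a rational polynomial of weight 8, with $p_k$ of weight $k$. These identities follow from the standard formulas [Mac, III.8]:
$$\sum_i\mathsf Q_iz^i=\exp\Big(2\sum_{k\text{ odd}}\frac{p_kz^k}k\Big),\qquad \mathsf Q_{ij}=\mathsf Q_i\mathsf Q_j+2\sum_{l=1}^j(-1)^l\mathsf Q_{i+l}\mathsf Q_{j-l},$$
$$8\,\mathsf P_{(i,j,k)}=\mathsf Q_{ij}\mathsf Q_k-\mathsf Q_{ik}\mathsf Q_j+\mathsf Q_{jk}\mathsf Q_i.$$
In particular, $p_7$ enters $8\mathsf R$ only through the term $-2\mathsf Q_7\mathsf Q_1$.

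Let $\chi_d=12+((1-d)^{12}-1)/d\in\mathbb Z[d]$ be the Euler characteristic of a smooth hypersurface of degree $d$ in $\mathbb P^{11}$. Put $\kappa=4D+D/3+D/5+D/c$.

**Lemma 5.** *Write $d=Dt$. There is a polynomial $\beta\in\mathbb Z[t]$ of degree at most 2, independent of $a$, such that*
$$\chi(Z)=D^2t^3\big(\beta(t)\mathsf S-2\mathsf R\big),\tag{6}$$
$$\chi(X)+\mu\chi(Z)=\chi_d-\mu D^3t^4(\kappa t-12)\,\mathsf S.\tag{7}$$

*Proof.* We have $d_1d_2d_3=D^2t^3$. Also $c_1(\Lambda^2\mathcal F)=3dh$ and $c_2(\Lambda^2\mathcal F)=3d^2h^2+2c_2(\mathcal F)$. From $c(TZ)=(1+h)^{12}/c(N_Z)$ we get
$$c_2(TZ)=\beta(t)h^2-2c_2(\mathcal F),\qquad K_Z+dh=(\kappa t-12)h.$$
Now (4) gives (6).

Let $Y$ be a general hypersurface of degree $d$. The Parusiński–Pragacz formula [PP] says that $\chi_d-\chi(X)$ is the sum, over the strata $S$ of a Whitney stratification of $X$, of $(\chi(F_S)-1)\chi(S\setminus Y)$. Here $F_S$ is the Milnor fibre along $S$.

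By (2) we may use the strata $X\setminus Z$ and $Z$, and $F_Z$ is homotopy equivalent to a wedge of $\mu$ spheres of dimension 8. Therefore $\chi_d-\chi(X)=\mu\chi(Z\setminus Y)$. Adjunction gives $\chi(Z\cap Y)=-d(\kappa t-12)\deg Z$, and $\deg Z=D^2t^3\mathsf S$ by (4). This proves (7). ∎

## 5. Two Euler characteristics determine the cone

**Theorem 6.** *Let $V,V'$ be constructed from admissible lists. If $\chi(Z)=\chi(Z')$ and $\chi(X)=\chi(X')$, then $V$ and $V'$ are semialgebraically bi-Lipschitz equivalent.*

### 5.1. A neighbourhood of the singular set

By (3), the normal bundle of $P$ in $S^{23}$ has $c_1=0$, so $P$ is spin. Smale [Sm1] proved that closed simply connected spin 5-manifolds are classified by $H_2$. By Lemma 4 and (1),
$$P\cong P_b:=\#_b(S^2\times S^3),\qquad b=\chi(Z)-3.$$
Embed $P_b$ in $\mathbb R^6$ as the boundary of a neighbourhood of a wedge of 2-spheres. Let $\tau_0$ be the resulting stable framing.

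A *tube* is a Nash diffeomorphism from a neighbourhood of $P$ in $S^{23}$ to a neighbourhood of $P\times0$ in $P\times\mathbb C^9$ that is the identity on $P$ and transforms $f$ into $g$. A tube frames the normal bundle of $P$. It therefore defines a stable framing $\tau$ of $P$.

**Lemma 7.** *There are a tube and a diffeomorphism $P\cong P_b$ under which $\tau$ is homotopic to $\tau_0$.*

*Proof.* On $P$, the bundles $K=\ker A$ and $K^\perp$ have rank at least 4 and $c_1=0$. They are trivial, because $H^4(P)=0$ and $\pi_4SU(k)=0$ for $k\ge3$. By polynomial approximation and orthogonal projection, they have Nash frames. These form a Nash map $G:P\to GL_{2m}(\mathbb C)$.

Let $r$ be the nearest-point retraction onto $P$, and apply (2) with the matrix $G(r(x))$. The terms involving $dG$ do not contribute to $dy$ along $P$, since $AK=0$ there. By transversality and the inverse function theorem, $(r,y,u,v,w)$ is a tube.

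The manifold $P_b$ has an orientation-reversing diffeomorphism. So we can identify $P$ with $P_b$ in such a way that $\tau$ and $\tau_0$ give the same orientation. Their difference is then a class
$$\alpha\in[P,SO]=H^3(P)=\operatorname{Hom}(H_3(P),\mathbb Z).$$

We claim that $\alpha$ is divisible by 2. Take a sphere $S_j$ as in §2.2. As a smooth bundle, $j^*\mathcal F\cong\mathcal O(d)\oplus\mathcal O^3$. So $j^*N_Z$ splits with degrees
$$(d,d,d,0,0,0,d_1,d_2,d_3).$$
The six nonzero degrees are odd. For the framing given by this splitting, Lemma 2 gives
$$q(S_j)\equiv\tfrac12(2+6-12)\equiv0\pmod2.$$

Both this framing and the tube framing come from frames of $K$, up to nowhere-zero scalar functions. Such functions on $S^3$ are null-homotopic. So up to homotopy the two framings differ by a map that factors through
$$\Lambda^2:SU(4)\to SO(6)\subset U(6).$$
As a real representation of $SO(6)$, $\mathbb C^6$ is $\mathbb R^6\oplus\mathbb R^6$. The difference is therefore even in $\pi_3SO$, and $q_\tau(S_j)=0$.

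By (q2), also $q_{\tau_0}(S_j)=0$. By (q1), $\alpha$ is even on every $S_j$. These spheres generate $H_3(P)$, which proves the claim.

Finally, the complex special orthogonal group of $y_1y_2+y_3y_4+y_5y_6$ has a maximal compact subgroup $\Gamma\cong SO(6)$. For any Nash map $\gamma:P\to\Gamma$, replacing $y$ by $\gamma(r(x))y$ gives another tube. This changes $\alpha$ by $\pm2[\gamma]$. The map $[P,SO(6)]\to[P,SO]$ is onto because $\dim P=5$. So we can arrange that $\alpha=0$. ∎

### 5.2. The link as a manifold

Fix a tube as in Lemma 7. It identifies $L$ near $P$ with $P\times C$ near $P\times0$. By Lemma 3, this gives $L$ the structure of a closed smooth 21-manifold. The structure is the usual one on $L^\circ=L\setminus P$, and $P$ has a product neighbourhood $P\times D^{16}$.

The link of any hypersurface germ in $\mathbb C^{12}$ is 9-connected [Mi, Theorem 5.2]. Since $P$ has codimension 16, $L^\circ$ is also 9-connected, and $H_i(L^\circ)=H_i(L)$ for $i\le14$. The normal bundle of $L^\circ$ in $S^{23}$ is framed by $df$, so $L^\circ$ is stably parallelizable.

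By the Gysin sequence, $H_i(X)\cong H_i(\mathbb P^{11})$ for $i\le9$. Poincaré duality on $X$ then shows that $H_{10}(X)$ is free of rank $\chi(X)-10$ and that $H_{11}(X)=0$. The Gysin sequence also gives exact sequences
$$0\to H_{10}(L)\xrightarrow{\pi_*}H_{10}(X)\xrightarrow{h^5}\mathbb Z\to0,$$
$$H_{12}(X)\xrightarrow{\cap h}H_{10}(X)\xrightarrow{\pi^!}H_{11}(L)\to0.$$
In particular, $H_{10}(L)$ is free of rank $\chi(X)-11$.

The class $\lambda=h^5\cap[X]$ satisfies $\pi^!\lambda=0$ and $h^5(\lambda)=d$. For any $\gamma\in H_{10}(X)$, the class $d\gamma-h^5(\gamma)\lambda$ lies in the image of $\pi_*$. Hence
$$d\,H_{11}(L)\subset\pi^!\pi_*H_{10}(L).\tag{8}$$

**Lemma 8.** *If $\nu$ is the normal bundle of an embedded 11-sphere in $L$, then $\nu\oplus\mathbb R$ is trivial.*

*Proof.* Let $\xi$ be the normal field of $L^\circ\subset S^{23}$ with $df(\xi)=1$. For $x\in H_{11}(L^\circ)$, let $\theta(x)$ be the linking number of $x$ with its push-off along $\xi$. We first show that $\theta(x)$ is even.

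We have $\theta(dx)=d^2\theta(x)$, and $d$ is odd. By (8), it suffices to treat $x=\pi^!\pi_*\alpha$ with $\alpha\in H_{10}(L^\circ)=\pi_{10}(L^\circ)$.

By the Whitney trick, $\pi_*\alpha$ is represented by an embedded 10-sphere $S$ in the simply connected 20-manifold $X\setminus Z$. The circle bundle has a section $\sigma$ over $S$, and $x$ is represented by
$$\widetilde S=\{e^{i\varphi}\sigma(s)\}\cong S^1\times S^{10}.$$
The normal bundle $\nu_S$ of $S$ in $X\setminus Z$ is stably trivial, because $L^\circ$ is stably parallelizable. So a generic section $\zeta$ of $\nu_S$ has an even number of zeros.

Since $f$ has degree $d$, the field $\xi'=e^{id\varphi}\xi$ along $\widetilde S$ is $S^1$-invariant. The push-off of $\widetilde S$ along $\xi'$ is therefore $\pi^{-1}(S')$ for a sphere $S'\subset\mathbb P^{11}\setminus X$.

The sphere $S$ lifts to $S^{23}$, so it bounds an 11-chain in $\mathbb P^{11}$. Since $11+10<22$, we may choose this chain disjoint from $S'$. Its preimage shows that $\widetilde S$ and $\pi^{-1}(S')$ have linking number zero.

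Thus $\pm\theta(x)$ is the algebraic number of zeros of a homotopy from $\xi$ to $\xi'$ through sections of the normal bundle $\pi^*\nu_S\oplus\mathbb C\xi$. Take the homotopy
$$\big(t(1-t)\zeta(s),\ (1-t+te^{id\varphi})\xi\big),\qquad0\le t\le1.$$
Its zeros are transverse. They occur where $t=\frac12$, $e^{id\varphi}=-1$ and $\zeta(s)=0$. Their number is even, so $\theta(x)$ is even.

Now take an embedded 11-sphere in $L$, and move it into $L^\circ$ by general position. It is unknotted in $S^{23}$ [Hae]. In the standard normal framing of the unknot, $\xi/|\xi|$ is a map $S^{11}\to S^{11}$ of even degree $\pm\theta$. The orthogonal complement of $\xi$, which is $\nu\oplus\mathbb R\,i\xi$, is the pull-back of $TS^{11}$ by this map. The class of $TS^{11}$ in $\pi_{10}SO(11)$ has order 2, so this pull-back is trivial. ∎

**Lemma 9.** *The complement of an open ball in $L$ is diffeomorphic to the complement $N$ of an open ball in $\#_{\chi(X)-11}(S^{10}\times S^{11})$.*

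*Proof.* Every embedded 10-sphere in $L$ can be moved into $L^\circ$. Its normal bundle is then stably trivial of rank 11, hence trivial.

Suppose that $H_{10}(L)\ne0$. Choose classes in $H_{10}(L)$ and $H_{11}(L)$ with intersection number 1. Both are spherical by the Hurewicz theorem, and both are represented by embedded spheres by Haefliger's embedding theorem [Hae]. By the Whitney trick, we may assume that the spheres meet transversely in one point.

A neighbourhood of their union is the plumbing of $S^{10}\times D^{11}$ with the disc bundle of the normal bundle $\nu$ of the 11-sphere. The same plumbing is a neighbourhood of a section and a fibre in the sphere bundle $S(\nu\oplus\mathbb R)$, where its complement is a ball. By Lemma 8 this sphere bundle is $S^{11}\times S^{10}$. Hence $L=L_1\#(S^{10}\times S^{11})$.

The manifold $L_1$ is 9-connected with free $H_{10}$. It inherits both statements about normal bundles, since spheres in $L_1$ can be moved off a ball. By induction, $L$ is a connected sum of $\chi(X)-11$ copies of $S^{10}\times S^{11}$ and a homotopy sphere. A homotopy 21-sphere minus an open ball is a disc, by the h-cobordism theorem. ∎

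### 5.3. Proof of Theorem 6

Choose tubes for $f$ and $f'$ as in Lemma 7. Since $\chi(Z)=\chi(Z')$, there is a diffeomorphism $\psi:P\to P'$ with $\psi^*\tau'\simeq\tau$. We may take $\psi$ to be Nash.

Choose small Nash coordinate balls $B\subset L$ and $B'\subset L'$ away from the tubes. Since $\chi(X)=\chi(X')$, Lemma 9 identifies both $L\setminus\operatorname{int}B$ and $L'\setminus\operatorname{int}B'$ with $N$. Using $\psi$ and the same small disc $D^{16}\subset C$ on both sides, we obtain two embeddings
$$\iota,\iota':P\times D^{16}\to\operatorname{int}N.$$

Fix a stable framing $\tau_N$ of $N$. Orient $N$ by $\tau_N$ and $P$ by $\tau$. Since $N$ has an orientation-reversing diffeomorphism, we may assume that both embeddings preserve orientation.

We claim that $\iota^*\tau_N$ induces the stable framing $\tau$ on $P$, up to homotopy. This may be checked on $P\times\{z\}$ with $z\ne0$. That submanifold is null-homotopic in the 9-connected manifold $L^\circ\setminus\operatorname{int}B$. So along it, $\tau_N$ agrees with the stable framing given by $df$, up to homotopy and a constant matrix.

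In tube coordinates, $df=dg_z$ is constant along $P\times\{z\}$. Hence the framing given by $df$ induces $\tau$, again up to a constant matrix. The orientations agree, so the claim follows. The same argument applies to $\iota'$.

The restrictions of $\iota$ and $\iota'$ to $P\times0$ are null-homotopic. They are isotopic because $21\ge2\cdot5+2$. After this isotopy, their normal framings differ by an element of $[P,SO(16)]=[P,SO]$. By the claim this element is zero. By uniqueness of tubular neighbourhoods, $\iota$ and $\iota'$ are ambient isotopic.

We obtain a diffeomorphism
$$\phi:L\setminus\operatorname{int}B\to L'\setminus\operatorname{int}B'$$
that equals $\psi\times\mathrm{id}_C$ in tube coordinates near $P$. There it is the restriction of the Nash diffeomorphism $\psi\times\mathrm{id}_{\mathbb C^9}$ between neighbourhoods in $S^{23}$. So near $P$ it is semialgebraic and bi-Lipschitz for the *Euclidean* distances on $L$ and $L'$.

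After an isotopy in a collar, we may assume that near $\partial B$ the map $\phi$ is, in the chosen coordinates, the radial extension of a Nash diffeomorphism of $S^{20}$. Extend it radially over $B$. This extension is semialgebraic and bi-Lipschitz, and it is a diffeomorphism off the centre $p$ of $B$.

Lemma 1, with $Y=P\cup\{p\}$, completes the proof. ∎

## 6. Equal Euler characteristics with different degrees

In this section $k$ ranges over $\{1,3,5,7\}$, and $T=2^J$ tends to infinity. Put $p_k^0=1+(D-1)^k$. Then $p_1^0=D$. Also $\mathsf S(p^0)=0$, because $\mathsf P_{(3,2,1)}$ vanishes in two variables.

**Lemma 10.** *There are an even integer $M_0>0$ and real numbers $\omega_k>0$ with the following property. Suppose that integers $p_k=p_k(T)$ satisfy*
$$p_k\equiv p_k^0\pmod{M_0},\qquad p_k\sim\omega_kT^k.$$
*Then for large $T$ they are the power sums of a list of positive integers of even length at least 8.*

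*Proof.* The matrix $\mathsf V=(j^k)$, with $j=1,2,3,4$, is invertible. Put $M_0=2|\det\mathsf V|$. Choose a multiple $B$ of $M_0$ so large that
$$n(\xi)=B(1,1,1,1)^T+M_0\mathsf V^{-1}\xi$$
has positive entries for every integer vector $\xi$ with $0\le\xi_k<2^k$. These entries are even integers.

Given such vectors $\xi^{(0)},\dots,\xi^{(J-1)}$, form the list consisting of $1$, $D-1$, and $n_j(\xi^{(i)})$ copies of $2^ij$ for all $i,j$. Its power sums are
$$p_k^0+b_k(T^k-1)+M_0\sum_{i<J}2^{ik}\xi_k^{(i)},\qquad b_k=\frac{B(1+2^k+3^k+4^k)}{2^k-1}.$$
The term $b_k(T^k-1)$ is a multiple of $M_0$. By expansion in base $2^k$, the last sum takes every integer value in $[0,T^k)$, independently for each $k$. So we can take $\omega_k=b_k+M_0/2$. ∎

**Proposition 11.** *There are pairs of admissible lists, with arbitrarily large degrees $d\ne d'$, such that $\chi(Z)=\chi(Z')$ and $\chi(X)=\chi(X')$.*

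*Proof.* We construct vectors $p,p'$ that satisfy the hypotheses of Lemma 10 and give equal values in (6) and in (7).

Substitute $p_1=Dt$. By (5), a fixed positive integer multiple of $\beta(t)\mathsf S-2\mathsf R$ has the form
$$\alpha tp_7+U(t,p_3,p_5).$$
Here $\alpha$ is a positive integer, and $U$ is an integer polynomial of weight at most 8, with $t$ of weight 1. Fix the constants
$$M_1=\alpha M_0,\qquad M_2=9DM_1,\qquad\ell=\kappa-12,\qquad s=\mu D^3\ell M_2.$$

*Step 1: the degrees.* The roots of $G(x)=x(\kappa x^3-12)$ lie in the open unit disc. So $G(x)$ and $G(x+s)$ have a nonzero resultant $\rho$. Choose a positive integer $x\equiv1\pmod{s\rho}$ with $Dx^3\sim\omega_1T$, and put $x'=x+s$. Set
$$t=x^3,\qquad p_1=d=Dt,\qquad\Phi=t^4(\kappa t-12)/\ell,$$
and define $t',d',\Phi'$ from $x'$ in the same way.

Then $t$ and $t'$ are odd and distinct. The numbers $t,t',\Phi,\Phi'$ are integers congruent to 1 modulo $M_2$, and $\Phi\equiv1\pmod\rho$. A common prime factor of $\Phi$ and $\Phi'$ would divide $G(x)$ and $G(x')$, hence $\rho$. This is impossible. Since $x\mid\Phi$ and $x'\mid\Phi'$, we conclude that
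$$\gcd(x\Phi,x'\Phi')=1.\tag{9}$$

*Step 2: the values of $\mathsf S$.* The values $\mathsf S(p)=\sigma$ and $\mathsf S(p')=\sigma'$ give equality in (7) exactly when
$$\Phi\sigma-\Phi'\sigma'=\Delta:=\frac{\chi_d-\chi_{d'}}{\mu D^3\ell}.\tag{10}$$
Since $s\mid d-d'$, the number $\Delta$ is an integer multiple of $M_2$. Since $d'/d\to1$, we have $\Delta=o(T^{11})$.

Choose multiples $\sigma_0,\sigma_0'$ of $M_2$ with $9\sigma_0\equiv-1\pmod x$ and $9\sigma_0'\equiv-1\pmod{x'}$. Put $\sigma=\sigma_0+M_2xz$ and $\sigma'=\sigma_0'+M_2x'z'$. Then (10) becomes
$$x\Phi z-x'\Phi'z'=(\Delta-\Phi\sigma_0+\Phi'\sigma_0')/M_2.$$
By (9) this has integer solutions. The resulting values of $\sigma$ fill an arithmetic progression with difference
$$M_2xx'\Phi'=O(T^{17/3})=o(T^6).$$
Choose a solution with $\sigma=\mathsf S(\omega)T^6+o(T^6)$. Since $\Phi\sim\Phi'$ and both have order $T^5$, equation (10) gives $\sigma'=\mathsf S(\omega)T^6+o(T^6)$.

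*Step 3: $p_3$ and $p_5$.* We have $-9\sigma\equiv1\pmod x$, and $x$ is odd. By Hensel's lemma, $-9\sigma$ is a square modulo $t=x^3$. By the Chinese remainder theorem, we can choose $p_3$ with
$$p_3^2\equiv-9\sigma\pmod t,\qquad p_3\equiv p_3^0\pmod{M_2},\qquad p_3=\omega_3T^3+O(T).$$
Define $p_5$ by
$$9Dt\,p_5=45\sigma-d^6+5d^3p_3+5p_3^2.\tag{11}$$
By (5), this says that $\mathsf S(p)=\sigma$.

The right side of (11) is divisible by $t$. Modulo $M_2$ it is congruent to $9Dp_5^0$, because $\sigma\equiv0$, $d\equiv D$, $p_3\equiv p_3^0$ and $\mathsf S(p^0)=0$. Since $t\equiv1\pmod{M_2}$ and $M_2=9DM_1$, it follows that $p_5$ is an integer congruent to $p_5^0$ modulo $M_1$.

Dividing (11) by $T^6$ shows that $p_5\sim\omega_5T^5$. Construct $p_3'$ and $p_5'$ from $\sigma'$ in the same way.

*Step 4: $p_7$.* Equality in (6) is the equation
$$t^3\big(\alpha tp_7+U(t,p_3,p_5)\big)=t'^3\big(\alpha t'p_7'+U(t',p_3',p_5')\big).\tag{12}$$
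Put $p_7=p_7^0+M_0y$ and $p_7'=p_7^0+M_0y'$. Then (12) prescribes the value of $M_1(t^4y-t'^4y')$. The prescribed value is divisible by $M_1$, because $(t,p_3,p_5)\equiv(t',p_3',p_5')\pmod{M_1}$.

By (9), $t$ and $t'$ are coprime. So there are integer solutions, and the values of $p_7$ fill a progression with difference $M_0t'^4=O(T^4)$. Choose one with $p_7\sim\omega_7T^7$. Dividing (12) by $T^{11}$ gives $p_7'\sim\omega_7T^7$.

Both $p$ and $p'$ now satisfy the hypotheses of Lemma 10. For large $T$ they are the power sums of lists $a$ and $a'$. These lists are admissible, since $t$ and $t'$ are odd. By Lemma 5, equations (10) and (12) give $\chi(Z)=\chi(Z')$ and $\chi(X)=\chi(X')$. ∎

**Proof of Theorem A.** For $n=12$, apply Theorem 6 to the pairs of lists in Proposition 11. For $n>12$, take the product of both cones with $\mathbb C^{n-12}$. This preserves degree, normality, irreducibility and semialgebraic bi-Lipschitz equivalence. ∎
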